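\documentclass[a4paper, oneside]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\bE{\mathbb E}
\def\bfE{\mathbf E}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\cS{\mathcal S}
\def\sD{\mathsf D}
\def\sJ{\mathsf J}
\def\op{\mathrm{op}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Infinite thermal conductivity for a two-dimensional anharmonic crystal with momentum conserving noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an unpinned crystal of anharmonic oscillators on the square lattice, with a noise that acts on the velocities only and conserves energy and momentum.
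We prove that its Green-Kubo thermal conductivity diverges, at every temperature and every intensity of the noise, when the potential is even and its second derivative varies by less than a universal factor.
The anharmonicity is fixed and does not vanish in any limit.
The Laplace transform of the current correlation at frequency $\lambda$ is shown to lie between $c\log\log(1/\lambda)$ and $C\log(1/\lambda)$.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Whether a crystal obeys Fourier's law is expected to depend on its dimension \cite{BLR00,LLP03}.
When momentum is conserved, long sound waves are damped slowly and carry energy over large distances.
The Green-Kubo integral for the conductivity should then diverge like a power in dimension one and like a logarithm in dimension two.
The logarithm has been observed in simulations of nonlinear lattices \cite{LL00,WHL12}.

Basile, Bernardin and Olla \cite{BBO06,BBO09} proposed to study this question after adding a noise that conserves energy and momentum.
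For harmonic springs they showed that the current correlation decays like $t^{-d/2}$, so that the conductivity is infinite for $d\le2$.
For even, uniformly convex potentials they obtained upper bounds, of order $(\log N)^2$ for a two-dimensional system of side $N$.
They left open whether the conductivity of these anharmonic crystals is in fact infinite.

In dimension one, anomalous transport has been proved for exponential interactions \cite{BG14} and for vanishing anharmonicity \cite{BGJS18}.
In dimension two, transport coefficients are known to diverge for stochastic lattice gases with product invariant measures \cite{LQSY04,LRY05}.
The general bounds on superdiffusion in \cite{Doyon22} assume a decay of dynamical three-point functions.
To our knowledge, infinite conductivity has not been proved for a two-dimensional crystal with nonlinear springs, with or without noise.
The dimension is marginal, so that no power of the wavelength can be lost in the estimates.
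Moreover the Gibbs measure is a massless gradient field, whose correlations are not summable.

In this article we prove the divergence for the two-dimensional model of \cite{BBO09}, under the condition $\sup V''\le(1+\delta)\inf V''$ on the potential, where $\delta>0$ is a universal constant.
If $\kappa(\lambda)$ denotes the Laplace transform of the current correlation in the limit of large volume, Theorem \ref{thm:main} states that
$$
  c\log\log\frac1\lambda\le\kappa(\lambda)\le C\log\frac1\lambda .
$$

Our argument has a parallel in the work of Olla and Xu \cite{OX20} on the equilibrium fluctuations of a chain.
They show that sound waves survive beyond the Euler time scale, by means of a quantitative \emph{Boltzmann-Gibbs principle}: the nonlinear part of the current is small in the $H_{-1}$ norm of the noise.
To prove it they use an elliptic dynamics that also moves the positions, and they estimate its relaxation by comparison with the harmonic case, under the same kind of condition on $V''$.
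We prove a principle of this type for a quadratic observable, the crystal momentum of the long sound waves.
Here the elliptic dynamics of the positions is only a tool in the proof, and is not added to the model.

Heuristically, if a wave of wavenumber $k$ is damped at rate $\nu(k)|k|^2$, then $\kappa(\lambda)$ is at least of order $\int(\lambda+\nu(k)|k|^2)^{-1}dk$.
Our estimates amount to $\nu(k)\lesssim\log(1/|k|)$, which is just enough.
The logarithm comes from the coupling of sound with the fluctuations of the temperature, and most of the work concerns this coupling.
We bound its spectral density with no loss (Proposition \ref{prop:bg}), and we remove its longest waves by a second correction (Proposition \ref{prop:stream}).

Several tools are borrowed.
The use of test functions to bound the resolvent from below is that of \cite{LQSY04,LRY05}, and a double logarithm already appears in \cite{LRY05}.
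Quadratic quantities that are almost conserved are also the basis of \cite{Doyon22}.
Corrections of the form $p\cdot\partial u$, with $u$ the solution of a Poisson equation, are standard in hypocoercivity \cite{DMS15}.
We differentiate the Langevin flow as in the Helffer-Sj\"ostrand representation \cite{HS94,NS97,GOS01}, and we deduce the decay of a semigroup from a variance inequality, as in \cite{GNO15}.

Our lower bound does not reach the predicted rate $\log(1/\lambda)$.
That rate remains an open problem, as do strongly anharmonic potentials and the deterministic dynamics.

\section{The microscopic model}
\label{sec:model}

Let $\Lambda=(\bZ/N\bZ)^2$, with unit vectors $e_1,e_2$.
A bond $b=(x,i)$ joins $x$ to $x+e_i$, and we set $\nabla_bq=q_{x+e_i}-q_x$.
Distances to $b$ are measured from $x$.
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for Euclidean products and norms, $\nabla^*$ for the adjoint of $\nabla$, and $\Delta=-\nabla^*\nabla$.

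Let $V$ be a smooth even function on $\bR$ with
\begin{equation}
\label{eq:assumptions}
  \inf V''>0,\qquad \sup|V^{(n)}|<\infty\quad\text{for all }n\ge2 .
\end{equation}
The atom $x$ has displacement $(q^1_x,q^2_x)$ and momentum $(p^1_x,p^2_x)$.
Each $q^a$ is defined up to an additive constant.
As in \cite{BBO09}, the energy is
$$
  \mathcal H=\sum_{a=1,2}\Big[\frac12\|p^a\|^2+U(q^a)\Big],\qquad U(q)=\sum_bV(\nabla_bq).
$$
For $\gamma>0$ the generator is $\cL=\cA+\gamma\cS$, where $\cA$ is the Liouville operator of $\mathcal H$.
The noise $\cS$ is either of the operators
$$
  \cS f=\sum_b\mathcal X_b^2f,\qquad\qquad \cS f=\sum_b(f\circ\sigma_b-f).
$$
Here, for a bond $b$ with ends $x$ and $y$, the map $\sigma_b$ exchanges the momenta of $x$ and $y$, and
$$
  \mathcal X_b=(p^2_y-p^2_x)(\partial_{p^1_y}-\partial_{p^1_x})-(p^1_y-p^1_x)(\partial_{p^2_y}-\partial_{p^2_x}).
$$
The first operator is the noise of \cite{BBO09}.

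Denote by $E$ the expectation for the Gibbs measure, proportional to $e^{-\mathcal H/T}$.
For this measure $\cA$ is antisymmetric and $\cS$ is symmetric.
The energy is conserved and has compact sublevel sets.
Hence smooth functions with compact support form a core for $\cL$ and for its adjoint $-\cA+\gamma\cS$.
Smooth functions whose derivatives grow polynomially belong to both domains.

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $V$, $T$ and $\gamma$.
Let $\cD(f)=E[f(-\cS f)]$.
We use three properties of the noise:
\begin{equation}
\label{eq:noise}
\begin{gathered}
  \sum_bE\big[(f\circ\sigma_b-f)^2\big]\lesssim\cD(f),\qquad
  \cD\big(\langle p^1,F(q^1)\rangle\big)\lesssim E\|\nabla F\|^2,\\
  \cD(f)\lesssim E[f^2]\quad\text{if $f$ is a polynomial of degree at most $3$ in the momenta.}
\end{gathered}
\end{equation}
The first holds because $\mathcal X_b$ generates the rotations of $p_y-p_x$, and $\sigma_b$ is the rotation by $\pi$.
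The second is a direct computation.
For the third, expand $f$ in products of Hermite polynomials.
The term $b$ of $\cS$ is bounded in degree at most $3$ and kills the products that do not involve the ends of $b$, while each product involves at most three sites.

By rescaling $q$, $p$ and time, which changes $\gamma$, we assume in all proofs that $T=1$ and $\inf V''=1$.
Our test functions depend only on the first components, so we write $q=q^1$, $p=p^1$ and $r=\nabla q$.
Let $\partial_x=\partial/\partial q_x$.
Its adjoint is $\partial_x^*=\partial_xU-\partial_x$, where $\partial U=\nabla^*V'(r)$.

For a function $Z(q)$, we denote by $D^nZ$ its $n$-th derivative, seen as a multilinear form on the Hilbert space of directions $\zeta\in\bR^\Lambda/\bR$ with norm $\|\nabla\zeta\|$.
Its Hilbert-Schmidt norm is $\|D^nZ\|$.
Since the Hessian of $U$ is at least $-\Delta$, the Brascamp-Lieb inequality \cite{BL76} gives
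\begin{equation}
\label{eq:bl}
  E\|Z-EZ\|^2\le E\|DZ\|^2,
\end{equation}
also when $Z$ takes values in a Hilbert space.
A \emph{bond derivative} of $Z$ is any family $(\sD_\beta Z)$, indexed by the bonds $\beta$, such that $\sum_x\zeta_x\partial_xZ=\sum_\beta\nabla_\beta\zeta\,\sD_\beta Z$ for all $\zeta$.
It satisfies $\|DZ\|^2\le\sum_\beta|\sD_\beta Z|^2$.

Some more notation will be needed.
The symbol $\int dk$ stands for the average over $k\in(2\pi/N)\Lambda$, and $\omega(k)=4\sum_i\sin^2(k_i/2)$ is the symbol of $-\Delta$.
For a random element $X$ of a Hilbert space and a random field $m=(m_x)$, let
$$
  \nn X^2=N^{-2}E\|X\|^2,\qquad s_m(k)=N^{-2}E\Big|\sum_xe^{ik\cdot x}m_x\Big|^2 .
$$
We call $s_m$ the spectral density.
A field on the bonds is treated as a pair of fields on the sites.
By \eqref{eq:bl} and the symmetry $q\to-q$,
\begin{equation}
\label{eq:densities}
  s_r\lesssim1,\qquad s_{V'(r)}\lesssim1,\qquad s_q(k)\le\omega(k)^{-1}\quad(k\ne0).
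\end{equation}

Finally, let $X$ be an array whose indices are sites or bonds.
Fix one index at some value and sum $|X|$ over the other indices.
We denote by $\|X\|_*$ the maximum of these sums, over the choice of the index and of its value.
If the indices are split into two nonempty groups, the resulting matrix has operator norm at most $\|X\|_*$, by Schur's test.

\section{Green-Kubo formula}
\label{sec:gk}

The total Hamiltonian energy current in the first direction is
$$
  J=-\frac12\sum_{a=1,2}\sum_x(p^a_x+p^a_{x+e_1})V'(q^a_{x+e_1}-q^a_x).
$$
Let $\bE$ be the expectation for the stationary process, and define
$$
  \kappa_N(\lambda)=\frac1{T^2N^2}\int_0^\infty e^{-\lambda t}\,\bE[J(t)J(0)]\,dt,\qquad\lambda>0 .
$$
The Green-Kubo conductivity is obtained by letting $N\to\infty$ and then $\lambda\to0$, up to a constant contributed by the noise \cite{BBO09}.

\begin{thm}
\label{thm:main}
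There is a universal $\delta>0$ with the following property.
Let $V$ be even, satisfy \eqref{eq:assumptions}, and
\begin{equation}
\label{eq:contrast}
  \sup V''\le(1+\delta)\inf V''.
\end{equation}
Then for all $T,\gamma>0$ and either noise there are $c,C,\lambda_0>0$ such that, for $0<\lambda<\lambda_0$,
$$
  c\log\log\frac1\lambda\le\liminf_{N\to\infty}\kappa_N(\lambda)\le\limsup_{N\to\infty}\kappa_N(\lambda)\le C\log\frac1\lambda .
$$
\end{thm}

In \cite{BBO09} the conductivity is defined through the variance of the integrated current.
Up to the same constant, this is the limit of
$$
  \bar\kappa_N(t)=\frac1{2T^2tN^2}\,\bE\Big[\Big(\int_0^tJ(s)\,ds\Big)^2\Big].
$$

\begin{cor}
Under the assumptions of Theorem \ref{thm:main},
$$
  \limsup_{t\to\infty}\frac1{\log\log t}\,\limsup_{N\to\infty}\bar\kappa_N(t)>0 .
$$
\end{cor}

Indeed, $\kappa_N(\lambda)=\lambda^2\int_0^\infty te^{-\lambda t}\bar\kappa_N(t)\,dt$, and $\bar\kappa_N(t)\lesssim t$ uniformly in $N$.
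The corollary follows by Fatou's lemma.

\begin{rem}
An example is $V(r)=r^2/2+a(1-\cos r)$ with $|a|\le\delta/(2+\delta)$.
With the exchange noise, the proof applies without change to scalar displacements.
\end{rem}

From now on we assume the hypotheses of Theorem \ref{thm:main}.
All estimates are meant for $N$ large enough, depending on $\lambda$ and on the parameter $\epsilon$ introduced below.

\section{Divergence of the conductivity}
\label{sec:divergence}

For $0<\lambda<1/2$ define
$$
  \|f\|_{1}^2=N^{-2}E\big[f(\lambda-\gamma\cS)f\big],\qquad\|f\|_{-1}^2=N^{-2}E\big[f(\lambda-\gamma\cS)^{-1}f\big].
$$
Let $h=(\lambda-\cL)^{-1}J$.
Then $\kappa_N(\lambda)=N^{-2}E[Jh]=\|h\|_1^2$, and $E[Jf]=E[h(\lambda-\gamma\cS+\cA)f]$.
By the Cauchy-Schwarz inequality,
\begin{equation}
\label{eq:variational}
  \frac{N^{-2}E[Jf]}{\|f\|_1+\|\cA f\|_{-1}}\le\sqrt{\kappa_N(\lambda)}\le\|J\|_{-1}
\end{equation}
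for every smooth $f\ne0$ whose derivatives grow polynomially.

Let $H_a$ be the monic Hermite polynomials, so that $H_2(p)=p^2-1$.
For a kernel $Y=Y(x_1,\dots,x_n)$ depending on the positions, set
$$
  [Y]^2=N^{-2}E\big\langle Y,(\lambda-\Delta_{x_1}-\dots-\Delta_{x_n})^{-1}Y\big\rangle .
$$

\begin{lem}
\label{lem:walkers}
Let $n\le3$ and $1\le a_1,\dots,a_n\le4$.
If $Y$ vanishes whenever two of its arguments coincide, then
$$
  \Big\|\sum_{x_1,\dots,x_n}Y(x_1,\dots,x_n)\prod_iH_{a_i}(p_{x_i})\Big\|_{-1}\lesssim[Y].
$$
\end{lem}

We prove this at the end of the section.
Recall that $\int(\lambda+\omega)^{-1}dk\lesssim\log(1/\lambda)$.
Keeping only one of the Laplacians in $[Y]$, we obtain
\begin{align}
  [Y]^2&\lesssim\log\frac1\lambda\ \sup_k\ N^{-2}\sum_{x_2,\dots,x_n}E\Big|\sum_{x_1}e^{ik\cdot x_1}Y\Big|^2\label{eq:fourier}\\
  &\le\log\frac1\lambda\ N^{-2}\sum_{x_2,\dots,x_n}E\Big(\sum_{x_1}|Y|\Big)^2,\label{eq:ell1}\\
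  [\nabla^*_{x_1}X]&\le\nn X .\label{eq:divergence}
\end{align}

The next lemma provides a test function built on the waves of length up to $1/\epsilon$.
It is proved in Section \ref{sec:bg}.

\begin{lem}
\label{lem:test}
There is $\epsilon_0>0$ such that, for $0<\epsilon\le\epsilon_0$ and $\lambda\le\epsilon^2$, one can find a test function $f_\epsilon$ for \eqref{eq:variational} and a field $m^\epsilon=m^\epsilon(q)$ with
\begin{gather}
  N^{-2}E[Jf_\epsilon]\gtrsim\log(1/\epsilon),\label{eq:gain}\\
  \|f_\epsilon\|_1^2+\Big\|\cA f_\epsilon-\sum_xH_2(p_x)m^\epsilon_x\Big\|_{-1}^2\lesssim\log(1/\lambda),\label{eq:cost}\\
  s_{m^\epsilon}(k)\lesssim\log(1/\epsilon)\,\min\{1,\epsilon^{-8}\omega(k)\}^2.\label{eq:heat}
\end{gather}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Lemma \ref{lem:walkers} with $n=1$ to each component of $J$.
By \eqref{eq:densities} and \eqref{eq:fourier}, $\|J\|_{-1}^2\lesssim\log(1/\lambda)$.
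This is the upper bound.

For the lower bound, let $n$ be the integer with $4^n\le\frac12\log(1/\lambda)<4^{n+1}$.
For $n\le j\le2n$ put $\epsilon_j=\exp(-2^j)$, so that $\lambda\le\epsilon_j^2$.
Define
$$
  f=\sum_{j=n}^{2n}2^{-j}f_{\epsilon_j},\qquad\bar m=\sum_{j=n}^{2n}2^{-j}m^{\epsilon_j}.
$$
By \eqref{eq:gain}, $N^{-2}E[Jf]\gtrsim n$.
By \eqref{eq:cost},
$$
  \|f\|_1+\Big\|\cA f-\sum_xH_2(p_x)\bar m_x\Big\|_{-1}\lesssim\sum_{j\ge n}2^{-j}\,2^n\lesssim1 .
$$
Let $\theta_j=\min\{1,\epsilon_j^{-8}\omega\}$.
Then $\int\theta_j(\lambda+\omega)^{-1}dk\lesssim\int(\epsilon_j^8+\omega)^{-1}dk\lesssim2^j$.
Hence \eqref{eq:heat} gives
$$
  [\bar m]^2=\int\frac{s_{\bar m}}{\lambda+\omega}\,dk\lesssim\sum_{i,j}2^{-(i+j)/2}\int\frac{\theta_i\theta_j}{\lambda+\omega}\,dk\lesssim\sum_{i,j}2^{-|i-j|/2}\lesssim n .
$$
Lemma \ref{lem:walkers} and \eqref{eq:variational} now yield $\kappa_N(\lambda)\gtrsim n^2/n=n$, and $n$ is of order $\log\log(1/\lambda)$.
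\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:walkers}]
Given a function $h$ and a tuple $\mathbf x$ of distinct sites, let $\hat h(\mathbf x)$ be the expectation of $h\prod_iH_{a_i}(p_{x_i})$ conditioned on the positions.
Let $\mathbf x^b$ be obtained from $\mathbf x$ by transposing the ends of $b$.
Then $\hat h(\mathbf x^b)-\hat h(\mathbf x)$ is the corresponding coefficient of $h\circ\sigma_b-h$.
By Bessel's inequality and \eqref{eq:noise},
$$
  E\sum_{\mathbf x}\Big[\lambda\hat h(\mathbf x)^2+\sum_b\big(\hat h(\mathbf x^b)-\hat h(\mathbf x)\big)^2\Big]\lesssim N^2\|h\|_1^2 .
$$
Extend $\hat h$ to $\Lambda^n$ by its value at a nearest tuple of distinct sites.
Two neighbours in $\Lambda^n$ then carry the values of two tuples that are joined by a bounded number of transpositions.
Each pair $(\mathbf x,b)$ is used a bounded number of times in these paths.
Therefore $E\langle\hat h,(\lambda-\sum_i\Delta_{x_i})\hat h\rangle\lesssim N^2\|h\|_1^2$.
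It follows that $N^{-2}|E\langle Y,\hat h\rangle|\lesssim[Y]\,\|h\|_1$, which is the claim by duality.
\end{proof}

\section{Boltzmann-Gibbs principle}
\label{sec:bg}

Fix $0<\epsilon\le1/2$ and write $\Theta=\log(1/\epsilon)$.
Let $(\nabla^\circ q)_x=(q_{x-e_1}-q_{x+e_1})/2$, and define
$$
  \psi=\nabla^\circ(\epsilon^2-\Delta)^{-2},\qquad\phi=-\Delta\psi,\qquad\hat\phi(k)=\frac{-i\,\omega(k)\sin k_1}{(\epsilon^2+\omega(k))^2}.
$$
These are antisymmetric convolutions.
They act on each component of a bond field and commute with $\nabla$.
We have
\begin{equation}
\label{eq:phi}
  \|\psi\|_*\le\epsilon^{-4},\qquad\int|\hat\phi|\,dk\lesssim1,\qquad\int|\hat\phi|^2dk\lesssim\Theta,\qquad\int\frac{|\hat\phi|^2}\omega\,dk\lesssim\epsilon^{-2}\Theta .
\end{equation}

The crystal momentum of the long waves is $\langle p,\phi q\rangle$.
It satisfies $\cA\langle p,\phi q\rangle=-g$, where
$$
  g=\sum_x\partial_x^*(\phi q)_x=\langle V'(r),\phi r\rangle .
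$$
Since $\phi$ is antisymmetric, any multiple of $r$ can be subtracted from $V'(r)$ in this formula.
So $g$ is the nonlinear part of the momentum current, tested against the random field $\phi r$.

Let $\cG=\sum_x\partial_x^*\partial_x$, and let $P_t=e^{-t\cG}$ be the Langevin semigroup of the positions.
Define
$$
  u=\int_0^{N^2}P_tg\,dt,\qquad F=\phi q-\partial u,\qquad m_x=\partial_xF_x=-\partial_x^2u .
$$
Then $\sum_x\partial_x^*F_x=P_{N^2}g$.
Using again the antisymmetry of $\phi$,
\begin{equation}
\label{eq:first}
  \cA\langle p,F\rangle=-P_{N^2}g-\sum_{x\ne y}p_xp_y\,\partial_x\partial_yu+\sum_xH_2(p_x)m_x .
\end{equation}
The last term is the coupling with the temperature.
The following estimate is our Boltzmann-Gibbs principle.

\begin{prop}
\label{prop:bg}
We have $\nn{P_{N^2}g}\to0$ as $N\to\infty$, and
$$
  \nn{\partial u}^2+\nn{D\partial u}^2\lesssim\Theta,\qquad\sup_ks_m(k)\lesssim\Theta .
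$$
\end{prop}

This alone gives $[m]^2\lesssim\Theta\log(1/\lambda)$, which is too large.
The longest waves of $m$ are removed with the help of the next result.

\begin{prop}
\label{prop:stream}
There is a decomposition
$$
  m_x=\sum_y\partial_y^*G_{xy}+(\nabla^*j)_x+\rho_x,
$$
covariant under translations, in which $\partial_yG_{xy}$ is antisymmetric in $(x,y)$, $s_j\lesssim\epsilon^{-8}$, and $\nn\rho\to0$ as $N\to\infty$.
Moreover, for a suitable bond derivative and for every $q$,
\begin{equation}
\label{eq:G}
  \|G\|_*+\|\partial G\|_*+\|\sD\partial G\|_*\lesssim\epsilon^{-4}.
\end{equation}
\end{prop}

The two propositions are proved in Sections \ref{sec:relaxation} and \ref{sec:stream}.

\begin{proof}[Proof of Lemma \ref{lem:test}]
Let $\chi=\exp(\epsilon^{-8}\Delta)$.
Its kernel is positive and even, and
\begin{equation}
\label{eq:chi}
  \|\chi\|_{\ell^\infty}\le\|\chi\|_{\ell^2}\lesssim\epsilon^4,\qquad\|\nabla\chi\|_{\ell^1}\lesssim\epsilon^4 .
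\end{equation}
Put $\tilde G_{xy}=\sum_z\chi(x-z)G_{zy}$, $m^\epsilon=(1-\chi)m$, and
$$
  f_\epsilon=\langle p,F\rangle+\sum_{x\ne y}H_2(p_x)\,p_y\,\tilde G_{xy}+\frac13\sum_xH_3(p_x)\tilde G_{xx}.
$$
The bound \eqref{eq:heat} follows at once from Proposition \ref{prop:bg}.

We first prove \eqref{eq:gain}.
Only $\langle p,F\rangle$ is correlated with $J$, and
$$
  E[Jf_\epsilon]=-\frac12\sum_xE\big[V'(r_{(x,1)})(F_x+F_{x+e_1})\big].
$$
The part $\partial u$ of $F$ contributes $O(N^2\sqrt\Theta)$.
For the part $\phi q$, write
$$
  V'(r)=\nabla(-\Delta)^{-1}\partial U+\Pi^\perp\big(V'(r)-r\big),
$$
where $\Pi^\perp$ projects on the kernel of $\nabla^*$.
The first term is computed exactly by integration by parts.
The second has spectral density at most $\delta^2$, by \eqref{eq:bl} and \eqref{eq:contrast}.
With \eqref{eq:densities} we get
$$
  N^{-2}E\big[J\langle p,\phi q\rangle\big]\ge\int\frac{\sin^2k_1}{(\epsilon^2+\omega)^2}\,dk-\delta\int\frac{dk}{\epsilon^2+\omega}.
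$$
Both integrals are comparable to $\Theta$, with universal constants.
So \eqref{eq:gain} holds if $\delta$ and $\epsilon_0$ are small.

Next, \eqref{eq:G} and \eqref{eq:chi} give $\sum_y\tilde G_{xy}^2\lesssim1$ for all $x$ and $q$.
By \eqref{eq:noise}, \eqref{eq:densities}, \eqref{eq:phi} and Proposition \ref{prop:bg}, and since $\lambda\le\epsilon^2$,
$$
  \|f_\epsilon\|_1^2\lesssim\lambda\nn F^2+\nn{\nabla F}^2+\nn{\tilde G}^2\lesssim\Theta\le\log(1/\lambda).
$$

It remains to estimate $\cA f_\epsilon$.
On functions of $(q,p)$ we have $\cA=\sum_x[(p_x-\partial_{p_x})\partial_x-\partial_{p_x}\partial_x^*]$.
Here $p-\partial_p$ maps $H_a$ to $H_{a+1}$, and $\partial_p$ maps $H_a$ to $aH_{a-1}$.
From \eqref{eq:first} and Proposition \ref{prop:stream},
$$
  \cA f_\epsilon-\sum_xH_2(p_x)m_x^\epsilon=I_1+I_2+I_3+I_4+I_5,
$$
where, with all sums running over distinct sites,
\begin{align*}
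  I_1&=-P_{N^2}g+\sum H_2(p_x)\,(\chi\rho+\nabla^*\chi j)_x,\\
  I_2&=-\sum p_xp_y\,\partial_x\partial_yu,\qquad\qquad I_3=-2\sum p_xp_y\,(\partial_xU)\,\tilde G_{xy},\\
  I_4&=2\sum p_xp_y\,\partial_x\tilde G_{xy}+\sum H_3(p_x)p_y\Big(\partial_x\tilde G_{xy}+\frac13\partial_y\tilde G_{xx}\Big)+\sum H_2(p_x)p_yp_z\,\partial_z\tilde G_{xy},\\
  I_5&=\sum H_2(p_x)H_2(p_y)\,\partial_y\tilde G_{xy}+\frac13\sum H_4(p_x)\,\partial_x\tilde G_{xx}.
\end{align*}
We show that $\|I_l\|_{-1}^2\lesssim\log(1/\lambda)$ for each $l$, using Lemma \ref{lem:walkers}.

In $I_1$, the terms with $g$ and $\rho$ have squared norm $\lesssim\lambda^{-1}(\nn{P_{N^2}g}^2+\nn\rho^2)$, which vanishes as $N\to\infty$.
By \eqref{eq:divergence}, $[\nabla^*\chi j]^2\lesssim\|\chi\|_{\ell^2}^2\sup s_j\lesssim1$.

The kernel of $I_2$ is $-\partial_x\partial_yu-\mathbf 1_{x=y}m_x$.
We have $[\partial\partial u]^2\le\nn{D\partial u}^2\lesssim\Theta$, and
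$$
  [\mathbf 1_{x=y}m_x]^2=\iint\frac{s_m(k+k')}{\lambda+\omega(k)+\omega(k')}\,dk\,dk'\lesssim\Theta .
$$

In the kernel of $I_3$ we may restore the diagonal, at a cost $\lesssim\log(1/\lambda)$ by \eqref{eq:ell1}.
With $X((x,i),y)=V'(r_{(x,i)})\tilde G_{xy}$,
$$
  (\partial_xU)\,\tilde G_{xy}=\nabla_x^*X+\sum_iV'(r_{(x-e_i,i)})\big(\tilde G_{xy}-\tilde G_{x-e_i,y}\big).
$$
For the first term use \eqref{eq:divergence} and $\nn X\lesssim1$.
For the second use \eqref{eq:ell1} and the bound $\sum_x|\tilde G_{xy}-\tilde G_{x-e_i,y}|\le\|\nabla\chi\|_{\ell^1}\|G\|_*\lesssim1$.
The same bound holds for the sum over $y$, so Schur's test leaves only the factor $\nn{V'(r)}^2\lesssim1$.

For $I_4$ use \eqref{eq:ell1}, together with
\begin{gather*}
  \sum_y\big(|\partial_x\tilde G_{xy}|+|\partial_y\tilde G_{xx}|\big)\le2\|\chi\|_{\ell^\infty}\|\partial G\|_*\lesssim1,\\
  \sum_x\Big(\sum_z|\partial_z\tilde G_{xy}|\Big)^2\le\|\chi\|_{\ell^2}^2\|\partial G\|_*^2\lesssim1 .
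\end{gather*}

In $I_5$, the mean $E[\partial_y\tilde G_{xy}]$ is an odd function of $x-y$.
It does not contribute to either sum, so we may center the kernels.
By \eqref{eq:bl}, for all $x$ and $k$,
\begin{align*}
  \mathrm{Var}\Big(\sum_{y:\,y\ne x}e^{ik\cdot y}\partial_y\tilde G_{xy}\Big)&\le E\sum_\beta\Big(\sum_z\chi(x-z)\sum_y|\sD_\beta\partial_yG_{zy}|\Big)^2\lesssim\|\chi\|_{\ell^2}^2\,\epsilon^{-8}\lesssim1,\\
  \mathrm{Var}\Big(\sum_ye^{ik\cdot y}\partial_y\tilde G_{yy}\Big)&\le\|\chi\|_{\ell^\infty}^2\,E\sum_\beta\Big(\sum_{y,z}|\sD_\beta\partial_yG_{zy}|\Big)^2\lesssim N^2 .
\end{align*}
Now \eqref{eq:fourier} applies to both sums, and \eqref{eq:cost} is proved.
\end{proof}

\section{Relaxation of the positions}
\label{sec:relaxation}

In this section we prove Proposition \ref{prop:bg}.
Let $q(t)$ solve
$$
  dq=-\nabla^*V'(\nabla q)\,dt+\sqrt2\,dB,\qquad q(0)=q,
$$
and let $\bfE$ be the expectation over the Brownian motions.
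Then $P_tZ(q)=\bfE[Z(q(t))]$.
Put $r(t)=\nabla q(t)$ and $a_b(t)=V''(r_b(t))\in[1,1+\delta]$.
Let $\Gamma_{t,s}$ be the propagator of the linearized equation $\partial_t\zeta=-\nabla^*a(t)\nabla\zeta$, and let $K_{t,s}=\nabla\Gamma_{t,s}\nabla^*$.
The comparison with the harmonic case is contained in the following deterministic estimate, proved in Section \ref{sec:kernel}.

\begin{lem}
\label{lem:kernel}
For every $\alpha\in(0,1/2)$ there are $\delta,c,C>0$ such that the following holds when $1\le a\le1+\delta$.
For $0\le s\le t\le N^2$ one can write $\nabla\Gamma_{t,s}=\sJ_{t,s}\nabla$ and $\Gamma_{t,s}\nabla^*=\nabla^*\sJ'_{t,s}$, and the entries at distance $d$ satisfy
$$
  |\sJ_{t,s}|+|\sJ'_{t,s}|+\sqrt\tau\,|\nabla\Gamma_{t,s}|+\tau|K_{t,s}|\le C\tau^{-1+2\alpha}e^{-cd/\sqrt\tau},\qquad\tau=1+t-s .
$$
\end{lem}

Below, $\tau^{\nu+}$ stands for $\tau^{\nu+C\alpha}$ with an absolute constant $C$.
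Only finitely many such estimates occur.
We fix $\alpha$ so that all these losses $C\alpha$ are below $1/8$.
This choice and the proof of \eqref{eq:gain} determine the universal $\delta$.

We now differentiate $r(t)$ with respect to the initial configuration.
The first derivatives are
$$
  \partial_xr_b(t)=(\nabla\Gamma_{t,0})(b,x),\qquad\sD_\beta r_b(t)=\sJ_{t,0}(b,\beta).
$$
Let $I$ be a collection of derivatives, each of type $\partial$ or $\sD$, and let $r^I$ be the corresponding derivative of $r$.
For $|I|\ge2$ it is given by Duhamel's formula
\begin{equation}
\label{eq:duhamel}
  r^I(t)=-\int_0^tK_{t,s}S^I(s)\,ds,\qquad S_b^I=\sum_\pi V^{(|\pi|+1)}(r_b)\prod_{I'\in\pi}r_b^{I'},
\end{equation}
where $\pi$ runs over the partitions of $I$ into at least two blocks.
This formula also fixes our choice of bond derivatives.
The corresponding derivative of $V'(r)$ is $a\,r^I+S^I$.

Each of these is an array $X=(X_b)$, with the index $b$ and one more index for each derivative.
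Besides $\|X\|_*$ we use three norms.
First, $|X|_\infty=\max_b\|X_b\|$.
Second, $|X|_\op$ is the operator norm of the matrix with rows $X_b$, after its entries are replaced by their absolute values.
Third, $\|X\|_{*,t}$ is the norm $\|\cdot\|_*$ after each entry is multiplied by $\exp(cd/(2\sqrt{1+t}))$, where $d$ is the diameter of its set of indices and $c$ is as in Lemma \ref{lem:kernel}.

\begin{lem}
\label{lem:derivatives}
Let $I$ consist of $n$ derivatives, $1\le n\le4$, of which $l$ are of type $\partial$.
Let $X$ be $r^I(s)$, $S^I(s)$ or $a(s)r^I(s)+S^I(s)$.
For $0\le s\le t\le N^2$, every initial configuration and every Brownian path,
\begin{gather*}
  \|X\|_{*,t}\lesssim(1+s)^{-\frac12\min\{l,2\}+},\qquad|X|_\infty\lesssim(1+s)^{-\frac12\min\{n+l,2\}+},\\
  |X|_\op\lesssim(1+s)^{-\frac12\min\{n+l-1,2\}+}.
\end{gather*}
\end{lem}

\begin{proof}
For $n=1$ we have $S^I=0$, and the bounds follow from Lemma \ref{lem:kernel} and Schur's test.
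The product $(XY)_b=X_b\otimes Y_b$ satisfies
$$
  \|XY\|_{*,t}\le\|X\|_{*,t}\|Y\|_{*,t},\qquad|XY|_\infty\le|X|_\infty|Y|_\infty,\qquad|XY|_\op\le|X|_\op|Y|_\infty .
$$
For the last inequality, note that the Gram matrix of $XY$ is the entrywise product $A\circ B$ of two Gram matrices, and that $\|A\circ B\|\le\|A\|\max_bB_{bb}$ in operator norm.
By induction, $S^I$ therefore obeys the three bounds.

Applying $K_{s,s'}$ multiplies each of the three norms by at most $\|K_{s,s'}\|_{*,t}\lesssim(1+s-s')^{-1+}$.
For $0\le\nu\le1$,
$$
  \int_0^s(1+s-s')^{-1+}(1+s')^{-\nu+}\,ds'\lesssim(1+s)^{-\nu+}.
$$
So the bounds pass from $S^I$ to $r^I$ through \eqref{eq:duhamel}.
\end{proof}

In the rest of this section $0\le t\le N^2$ and $\tau=1+t$.
We let $Y,Y'$ stand for $r(t)$ and $V'(r(t))$, in either order.
By stationarity, \eqref{eq:densities} and \eqref{eq:phi},
\begin{equation}
\label{eq:hs}
  \|\phi\|_{\mathrm{HS}}^2\lesssim N^2\Theta,\qquad E\,\bfE\|\phi Y'\|^2\lesssim N^2\Theta .
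\end{equation}
The next lemma plays the role that the spectral gap has in \cite{OX20}.

\begin{lem}
\label{lem:decay}
For $0\le n\le4$ we have $\nn{D^nP_tg}\lesssim\sqrt\Theta\,\tau^{-1+}$.
Moreover,
$$
  \nn{D\partial P_tg}\lesssim\sqrt\Theta\,\tau^{-3/2+},\qquad\nn{D^2\partial\partial P_tg}\lesssim\sqrt\Theta\,\tau^{-2+}.
$$
\end{lem}

\begin{proof}
The function $P_tg$ is invariant under translations and under $q\to-q$.
It changes sign under the reflection $q_x\to q_{-x}$, which preserves $U$ and reverses $\phi$.
Hence $P_tg$ and its derivatives of odd order have mean zero.
Also $E[\partial_x\partial_yP_tg]=0$: it is an odd function of $x-y$, and it is symmetric in $(x,y)$.
So \eqref{eq:bl} gives $\nn{D^nP_tg}\le\nn{D^{n+1}P_tg}$ for $n\le3$.

For $n=4$, apply four bond derivatives to $g(q(t))=\pm\langle Y,\phi Y'\rangle$.
If all of them fall on $Y$, the norm of the term is at most $|\sD^4Y|_\op\|\phi Y'\|$, and $|\sD^4Y|_\op\lesssim\tau^{-1+}$.
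If $i$ of them fall on $Y$, with $1\le i\le3$, the norm is at most
$$
  |\sD^iY|_\op\,\|\phi\|_{\mathrm{HS}}\,|\sD^{4-i}Y'|_\op\lesssim\tau^{-\frac{i-1}2-\frac{3-i}2+}\|\phi\|_{\mathrm{HS}}=\tau^{-1+}\|\phi\|_{\mathrm{HS}}.
$$
The first claim follows from \eqref{eq:hs} and Jensen's inequality.

For the other claims write $P_tg=\bfE[Z(q(t/2))]$ with $Z=P_{t/2}g$.
By the chain rule, the derivative $I$ of $Z(q(t/2))$ has norm at most
$$
  \sum_\pi\big\|(D^{|\pi|}Z)(q(t/2))\big\|\prod_{I'\in\pi}|r^{I'}(t/2)|_\op,
$$
where $\pi$ runs over all partitions of $I$.
A block containing $l\le2$ derivatives of type $\partial$ contributes $\lesssim\tau^{-l/2+}$.
We conclude by stationarity and the first claim.
\end{proof}

The spectral density of $m$ involves a trace of the Hessian of $P_tg$.
Hilbert-Schmidt norms do not control traces, so we must also use locality.

\begin{lem}
\label{lem:trace}
Let $M_x=D^2\partial_x^2P_tg$.
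For all deterministic $\eta$ with $|\eta_x|\le1$,
$$
  \nn{\textstyle\sum_x\eta_xM_x}\lesssim\sqrt\Theta\,\tau^{-5/4+}.
$$
\end{lem}

\begin{proof}
Let $R=\lceil\tau^{3/4}\rceil$.
By Lemma \ref{lem:decay},
\begin{equation}
\label{eq:near}
  R^2\sum_x\nn{M_x}^2\lesssim\Theta\,\tau^{-5/2+}.
\end{equation}
If $R>N/20$, the claim follows by the Cauchy-Schwarz inequality.
So assume $R\le N/20$.

The bilinear form $M_x$ is represented by the matrix $\bfE[\sD_\beta\sD_{\beta'}\partial_x^2\,g(q(t))]$.
Write $M_x=M'_x+M''_x$, where $M''_x$ keeps the entries for which both $\beta$ and $\beta'$ are at distance at least $R$ from $x$.
We claim that, uniformly in $\eta$,
\begin{equation}
\label{eq:far}
  \nn{\textstyle\sum_x\eta_xM''_x}\lesssim\sqrt\Theta\,\tau^{-5/4+}.
\end{equation}

We first deduce the lemma from \eqref{eq:far}.
Partition $\Lambda$ into rectangles $Q$ with sides between $R$ and $2R$.
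Choose cutoff functions $0\le\vartheta_Q\le1$ with $|\nabla\vartheta_Q|\lesssim1/R$, equal to $1$ within distance $R$ of $Q$.
We take $\vartheta_Q$ supported in the interior of the rectangle $Q^+$ obtained by enlarging $Q$ by $3R$ on each side.
Let $\Pi_Q\zeta=\vartheta_Q(\zeta-\bar\zeta_Q)$, where $\bar\zeta_Q$ is the average of $\zeta$ on $Q^+$.
The Poincar\'e inequality in $Q^+$ gives
\begin{equation}
\label{eq:poincare}
  \sum_Q\|\nabla\Pi_Q\zeta\|^2\lesssim\|\nabla\zeta\|^2 .
\end{equation}
Put $M_Q=\sum_{x\in Q}\eta_xM_x$, and define $M'_Q$ and $M''_Q$ in the same way.
Since $(1-\Pi_Q)\zeta$ is constant within distance $R$ of $Q$,
$$
  M'_Q(\zeta,\zeta')=M'_Q(\Pi_Q\zeta,\zeta')+M'_Q\big((1-\Pi_Q)\zeta,\Pi_Q\zeta'\big).
$$
Together with \eqref{eq:poincare}, this implies
$$
  \nn{\textstyle\sum_QM'_Q}^2\lesssim\sum_Q\nn{M'_Q}^2\lesssim R^2\sum_x\nn{M_x}^2+\sum_Q\nn{M''_Q}^2 .
$$
The last sum is the average of $\nn{\sum_Q\pm M''_Q}^2$ over all choices of signs.
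The lemma then follows from \eqref{eq:near} and \eqref{eq:far}.

To prove \eqref{eq:far}, distribute $\sD_\beta,\sD_{\beta'},\partial_x,\partial_x$ over $\langle Y,\phi Y'\rangle$ and estimate each term pathwise.
Call a quantity \emph{negligible} if it decays faster than every power of $\tau$.
By Lemma \ref{lem:derivatives}, the entries of diameter at least $R/3$ of any array in that lemma form an array of negligible norm $\|\cdot\|_*$.
There are four cases.

(i) All derivatives fall on $Y$.
By Schur's test, the term is at most a negligible multiple of $\|\phi Y'\|$.

(ii) Both $\partial_x$ and one bond derivative fall on $Y$, and the other falls on $Y'$.
The term is at most a negligible multiple of $\|\phi\|_{\mathrm{HS}}|\sD Y'|_\op$.

(iii) Each factor receives one $\partial_x$.
The two arrays share the index $x$, so their product has norm $\|\cdot\|_{*,t}\lesssim\tau^{0+}$.
The entries of $\phi$ are bounded, by \eqref{eq:phi}.
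The term is therefore at most a negligible multiple of $N$.

(iv) One factor receives $\partial_x^2$ and the other receives $\sD_\beta\sD_{\beta'}$.
Then $r(t)$ is differentiated twice, and by \eqref{eq:duhamel}
$$
  \phi\,r^I(t)=-\int_0^t\phi K_{t,s}\,S^I(s)\,ds,\qquad\phi K_{t,s}=(\phi\nabla\nabla^*)\,\sJ'_{t,s}.
$$
We have $\phi=\nabla^\circ\int_0^\infty(1-\epsilon^2\sigma)e^{-\epsilon^2\sigma}e^{\sigma\Delta}d\sigma$.
On $\bZ^2$, the third differences of $e^{\sigma\Delta}$ at distance $d$ are $\lesssim(1+\sigma)^{-5/2}e^{-cd/\sqrt{1+\sigma}}$.
After integration and periodization, the entries of $\phi\nabla\nabla^*$ are thus $\lesssim(1+d)^{-3}$.
It follows that $\|\phi K_{t,s}\|_*\lesssim\tau^{0+}$, and that the part of $\phi K_{t,s}$ at distance at least $R/3$ has norm $\|\cdot\|_*\lesssim\tau^{0+}/R$.

The entries of $\phi K_{t,s}$ at distance below $R/3$ contribute a negligible multiple of $N$.
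Indeed, since $\beta$ is at distance at least $R$ from $x$, one of the two arrays that they join has diameter at least $R/3$.
The other entries contribute at most a constant times
\begin{multline*}
  \frac{N\tau^{0+}}R\int_0^t\Big(\|\partial\partial V'(r(t))\|_*\,|S^{\sD\sD}(s)|_\op+\|S^{\partial\partial}(s)\|_*\,|\sD\sD V'(r(t))|_\op\Big)ds\\
  \lesssim\frac{N\tau^{0+}}R\int_0^t\Big(\tau^{-1}(1+s)^{-1/2}+(1+s)^{-1}\tau^{-1/2}\Big)ds\lesssim N\tau^{-5/4+}.
\end{multline*}
Now \eqref{eq:far} follows from \eqref{eq:hs} and Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bg}]
The bounds on $P_{N^2}g$ and on $D\partial u$ follow from Lemma \ref{lem:decay}, the second by integration in $t$.
Since $E[\partial u]=0$, \eqref{eq:bl} gives $\nn{\partial u}\le\nn{D\partial u}$.

We have seen that $\partial_x^2P_tg$ and its first derivatives have mean zero.
Apply \eqref{eq:bl} twice, and then Lemma \ref{lem:trace} with $\eta_x=e^{ik\cdot x}$.
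This gives
\begin{equation*}
  \sqrt{s_m(k)}\le\int_0^{N^2}\nn{\textstyle\sum_xe^{ik\cdot x}M_x}\,dt\lesssim\sqrt\Theta .\qedhere
\end{equation*}
\end{proof}

\section{Long waves of the temperature}
\label{sec:stream}

The vector field $F$ is almost divergence free for the Gibbs measure.
We write it as the divergence of an antisymmetric matrix, which has an explicit expression in terms of the flow.

\begin{proof}[Proof of Proposition \ref{prop:stream}]
For a vector field $W(q)\in\bR^\Lambda$ let $W^t=\bfE[\Gamma_{t,0}^{\mathsf T}W(q(t))]$.
By the Feynman-Kac formula, $W\mapsto W^t$ is the self-adjoint semigroup generated by $-(\cG+\partial\partial U)$.
It satisfies $(\partial Z)^t=\partial P_tZ$.
Take $W=\phi q$.
Then $E\langle\partial Z,W^t\rangle=E\langle\partial P_tZ,W\rangle=E[Z\,P_tg]$ for all test functions $Z$, that is, $\sum_y\partial_y^*W_y^t=P_tg$.

From $\partial_x\partial_y^*-\partial_y^*\partial_x=\partial_x\partial_yU$ we obtain
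$$
  -\frac d{dt}W_x^t=\partial_xP_tg+\sum_y\partial_y^*\big(\partial_yW_x^t-\partial_xW_y^t\big).
$$
Since $\phi=\nabla^*\psi\nabla$, we have $W_x^t=\bfE\langle\partial_xr(t),\psi r(t)\rangle$.
Integrating in time and using the antisymmetry of $\psi$,
$$
  F_x=W_x^{N^2}+\sum_y\partial_y^*\Omega_{xy},\qquad\Omega_{xy}=2\int_0^{N^2}\bfE\big\langle\partial_xr(t),\psi\,\partial_yr(t)\big\rangle\,dt .
$$
The matrix $\Omega$ is antisymmetric.
Apply $\partial_x$ and use the commutator again.
As $\partial_x\partial_yU=-V''(r_b)$ when $x$ and $y$ are the ends of $b$, we get the required decomposition with
$$
  G_{xy}=\partial_x\Omega_{xy},\qquad j_{(x,i)}=V''(r_{(x,i)})\,\Omega_{x,x+e_i},\qquad\rho_x=\bfE\big\langle\partial_x^2r(N^2),\psi r(N^2)\big\rangle .
$$
We subtract from $j$ its mean, which does not change $\nabla^*j$.
Clearly $\partial_yG_{xy}=\partial_x\partial_y\Omega_{xy}$ is antisymmetric.

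Consider the integrands of $G$, $\partial G$ and $\sD\partial G$.
In each term, both factors carry a derivative of type $\partial$, one of them carries at least two, and neither has order above four.
By Lemma \ref{lem:derivatives} and \eqref{eq:phi}, each term has norm $\|\cdot\|_*\lesssim\epsilon^{-4}(1+t)^{-3/2+}$.
Identifying two indices does not increase this norm.
Integration in $t$ proves \eqref{eq:G}.

By Lemma \ref{lem:kernel}, the entries of $\psi\,\partial r(t)$ are $\lesssim\epsilon^{-4}(1+t)^{-3/2+}$.
Also $\|\partial r(t)\|_*+\|\sD\partial r(t)\|_*\lesssim(1+t)^{-1/2+}$.
Hence $|\Omega_{xy}|\lesssim\epsilon^{-4}$ and $\|\sD j\|_*\lesssim\epsilon^{-4}$, and \eqref{eq:bl} gives $s_j\lesssim\epsilon^{-8}$.
Finally, $\nn\rho\lesssim\epsilon^{-4}(1+N^2)^{-1+}$ by Lemma \ref{lem:derivatives} and Schur's test.
\end{proof}

\section{Heat kernel estimates}
\label{sec:kernel}

It remains to prove Lemma \ref{lem:kernel}.
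The argument is the classical perturbation method of Campanato.
We extend $a$ periodically and work on $\bZ^2$.
All the kernels below are covariant under $N\bZ^2$.
Since $\tau\le1+N^2$, their periodizations obey the same bounds with other constants.

We use two known results.
The first is the Nash-Aronson bound for uniformly elliptic, time-dependent conductances \cite{GOS01,DD05}:
\begin{equation}
\label{eq:aronson}
  0\le\Gamma_{t,s}(x,y)\le C\tau^{-1}e^{-c|x-y|/\sqrt\tau}.
\end{equation}
The second is the mean value inequality \cite{Delmotte99}.
Let $Q_\ell=[-\ell^2,0]\times\{|x|_\infty\le\ell\}$.
If $\partial_tv=\Delta v$ in $Q_\ell$, then $\sup_{Q_{\ell/2}}v^2$ is at most a universal constant times the average of $v^2$ over $Q_\ell$.

\begin{lem}
\label{lem:gradient}
For every $\alpha\in(0,1/2)$ there are $\delta,C>0$ such that, if $1\le a\le1+\delta$ and $\partial_t\zeta=-\nabla^*a\nabla\zeta$ in $Q_R$ with $R\ge2$, then
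$$
  |\nabla\zeta(0,0)|\le CR^{-1+\alpha}\sup_{Q_R}|\zeta| .
$$
\end{lem}

\begin{proof}
We may assume that $R$ is large.
Let $\mathcal E(\ell)$ be the average of $|\nabla\zeta|^2$ over $Q_\ell$.
Let $v$ solve $\partial_tv=\Delta v$ in $Q_\ell$, with $v=\zeta$ on the parabolic boundary.
The energy inequality gives $\int_{Q_\ell}|\nabla(\zeta-v)|^2\le\delta^2\int_{Q_\ell}|\nabla\zeta|^2$.
The mean value inequality applies to the components of $\nabla v$.
So for $\theta\le1/4$ and $\theta\ell\ge4$,
$$
  \mathcal E(\theta\ell)\le C_1(1+\delta^2\theta^{-4})\,\mathcal E(\ell),
$$
with $C_1$ universal.
Choose $\theta$ with $2C_1\le\theta^{-2\alpha}$, and take $\delta=\theta^2$.
Iteration and Caccioppoli's inequality give
$$
  \mathcal E(4)\le CR^{2\alpha}\mathcal E(R/2)\le C'R^{2\alpha-2}\sup_{Q_R}\zeta^2 .
$$
By the equation, $|\partial_t\nabla_b\zeta|$ is controlled by the gradients on the bonds that touch $b$.
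Hence $|\nabla\zeta(0,0)|^2\le C\mathcal E(4)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:kernel}]
Apply Lemma \ref{lem:gradient} to $(t,x)\mapsto\Gamma_{t,s}(x,y)$ with $R=\sqrt{t-s}/2$.
For $t-s\le16$ use \eqref{eq:aronson} directly.
This gives
$$
  |\nabla\Gamma_{t,s}|\le C\tau^{-3/2+\alpha}e^{-cd/\sqrt\tau}.
$$
The transpose of $\Gamma_{t,s}$ is the propagator for the time-reversed coefficients, so the same bound holds for $\Gamma_{t,s}\nabla^*$.
Applying Lemma \ref{lem:gradient} to $\Gamma_{t,s}\nabla^*$ gives the bound on $K_{t,s}$.

To construct $\sJ$, fix $b=(x,i)$ and let $w(y)=(\nabla\Gamma_{t,s})(b,y)$.
Since $\Gamma_{t,s}$ preserves constants, $\sum_yw(y)=0$.
Measure distances in the $\ell^1$ norm.
Let $\bar w(y_2)=\sum_{y_1}w(y_1,y_2)$, and let $\mu(y_1)$ be the probability proportional to $e^{-c|y_1-x_1|/\sqrt\tau}$.
The function $w-\mu\otimes\bar w$ has zero sum on every row, and $\mu\otimes\bar w$ has zero sum on every column.
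Both obey the same bound as $w$, up to a constant.

Taking partial sums along rows for the first function and along columns for the second, we obtain a bond field $\sJ(b,\cdot)$ with $\nabla^*\sJ(b,\cdot)=w$.
Each partial sum is bounded by the tail on the side away from $x$, so it exceeds the bound on $w$ by at most a factor $C\sqrt\tau$.
This is the bound on $\sJ$.
The same construction for the transpose gives $\sJ'$.
\end{proof}

\end{document}
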